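\documentclass[a4paper,reqno,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\n}{\mathcal{N}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Infinitely many vortices with slowly growing energy]{Ginzburg-Landau solutions with infinitely many vortices and slowly growing energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha>0$ we construct entire solutions of the planar Ginzburg-Landau equation with infinitely many vortices and with energy $O(R^\alpha)$ in discs of radius $R$. Their zeroes form a Cantor-like hierarchy, obtained by iterating the four-vortex configuration of Pacard and Rivi\`ere. The correlation term of Ovchinnikov and Sigal is known to vanish, and the construction rests on computing the next term. The same computation rules out the collapse of well-separated vortices conjectured for the disc with boundary value $x^2/|x|^2$.
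\end{abstract}

\maketitle

\section{Introduction}
We study complex-valued solutions of the Ginzburg-Landau equation
\begin{equation}\label{GL}
-\Delta U=U(1-|U|^2)\qquad\hbox{in }\R^2=\C,
\end{equation}
whose energy on a set $D$ is
$$\mathcal E(U,D)=\frac12\int_D|\nabla U|^2+\frac14\int_D(1-|U|^2)^2.$$
Brezis, Merle and Rivi\`ere \cite{BMR} proved that a solution with finite potential energy satisfies $|U|\to1$ at infinity and
\begin{equation}\label{quant}
\int_{\R^2}(1-|U|^2)^2=2\pi(\deg U)^2.
\end{equation}
Its energy in $B_R$ is then $O(\ln R)$. Conversely, $|U|\to1$ implies that the potential energy is finite \cite{CWYY,LYYYZ}. The basic examples are the radial vortices $U_n=S_n(|x|)(x/|x|)^n$ \cite{CEQ,HeHe}. Up to translations and phases, $U_{\pm1}$ are the only such solutions of degree $\pm1$ \cite{Mir}, and the only nonconstant stable ones \cite{LiZh}.

\medskip\noindent Ovchinnikov and Sigal \cite{OvSi} proposed to build non-radial solutions from distant vortices $a_j$, of degrees $n_j$, in a forceless configuration: $\sum_{l\ne j}n_l/(a_j-a_l)=0$ for all $j$. The simplest one with degrees $\pm1$ has positions and degrees
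\begin{equation}\label{model}
(e_0,e_1,e_2,e_3)=(0,1,e^{2\pi i/3},e^{4\pi i/3}),\qquad(\sigma_0,\sigma_1,\sigma_2,\sigma_3)=(-1,1,1,1).
\end{equation}
The size of the configuration was to be fixed by a correlation term, homogeneous of degree $-2$. Esposito \cite{Esp} showed that this term vanishes for polygonal configurations and pointed to the need for higher-order expansions. Kurzke \cite{Kur} proved that it vanishes for every forceless configuration. A non-radial solution, of degree $8$ or $9$, has recently been obtained by Chen, Liu, Wei and Yang \cite{CLWY} through a continuation argument on cones.

\medskip\noindent As far as we know, all known solutions with infinite potential energy have at least linear energy growth. For nonconstant real solutions this growth is forced by Modica's monotonicity formula \cite{Mod}. One may therefore ask whether sublinear growth already implies \eqref{quant}. It does not, and no power bound does.

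\begin{theorem}\label{main}
Let $0<\alpha<1$. For every sufficiently large $L$ there is a solution $U=U^L$ of \eqref{GL} with the following properties.
\begin{enumerate}
\item[(i)] $\int_{\R^2}(1-|U|^2)^2=+\infty$, and $\mathcal E(U,B_R(x))\le CR^\alpha$ for all $x\in\R^2$ and $R\ge1$.
\item[(ii)] $U$ has infinitely many zeroes, all nondegenerate and at mutual distance at least $L/2$. Around each of them $U$ converges to $U_{\pm1}$ as $L\to\infty$, up to a phase.
\item[(iii)] For every $m\ge1$ the zeroes split into clusters of $4^m$ points, of total degree $\pm2^m$. Each consists of four clusters of the previous generation, which converge to $e_0,\dots,e_3$ as $L\to\infty$, after a similarity.
\item[(iv)] $|U(x)|\to1$ as $|x|\to\infty$ with $|x|\notin\Sigma$, for a set $\Sigma$ with $|\Sigma\cap(0,R)|\le CR^\alpha$.
\end{enumerate}
Different values of $L$ give non-congruent zero sets.
\end{theorem}

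\noindent Thus distant vortices in the pattern \eqref{model} do produce entire solutions, provided the pattern is repeated at infinitely many scales. By (iv), the theorem of \cite{CWYY,LYYYZ} fails if a very thin set of radii is exempted from its hypothesis.

\medskip\noindent The configuration \eqref{model} also appears in the problem
\begin{equation}\label{P}
-\Delta u=k^2u(1-|u|^2)\ \hbox{ in }B_1,\qquad u=\frac{x^2}{|x|^2}\ \hbox{ on }\partial B_1.
\end{equation}
Pacard and Rivi\`ere \cite[p.~12]{PaRi} asked whether vortices can collapse as $k\to\infty$. The conjectured example for \eqref{P} has vortices of degrees $\sigma_q$ at the points $le_q$, with $l\to0$. An attempt by Esposito and Wei to construct it, with $lk\to\infty$, is described in \cite{Esp}. No solution exists in this regime, with or without symmetry.

\begin{theorem}\label{disc}
Let $u_k$ solve \eqref{P} along a sequence $k\to\infty$, and assume that all its zeroes tend to the origin. Then the zero set of $u_k$ has diameter $O(1/k)$.
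\end{theorem}

\noindent At the scale $1/k$ one meets the classification of entire solutions of degree two, which we do not settle.

\medskip\noindent Both theorems come from Proposition \ref{second}. It shows that four vortices near $\lambda e_0,\dots,\lambda e_3$ carry a relative excess of potential energy asymptotic to $\tau(|\lambda|)$, where
$$\tau(a)=\frac{6\ln a}{a^4}.$$
Such a cluster tends to contract. In \eqref{P} the boundary pushes in the same direction, so there is no equilibrium. If the cluster is one of four similar clusters, however, the field of the other three can hold it open. The larger cluster inherits the excess and is held open in the same way, and so on. The main work is to make this uniform in the number of generations.

\medskip\noindent The closest earlier expansion is in \cite{CLWY}, where the potential energy yields a strict sign for separating vortices in a symmetric class on cones. We use Plancherel's theorem for the Hopf differential as in \cite{LiZh}; here it accounts for the cancellation of \cite{Esp,Kur}. Reducing the equation to the positions of the vortices follows the general plan of \cite{PaRi,dPKM}.

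\section{Solutions with prescribed vortices}
We write $x=re^{i\theta}$, $\jb x=1+|x|$ and $\partial=\frac12(\partial_1-i\partial_2)$. To a map $u=\rho e^{i\varphi}$ we associate
$$h=1-\rho^2,\qquad w=2i\,\partial\varphi,\qquad\omega=4\,\partial u\,\partial\bar u=4(\partial\rho)^2-\rho^2w^2,\qquad J=\det\nabla u.$$
Thus $w=1/x$ when $\varphi=\theta$. Let $S=S_1$ and $h_0=1-S^2$. Recall that $S'>0$ on $[0,\infty)$, and that $h_0=r^{-2}+O(r^{-4})$, an expansion which can be differentiated. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

If $\Delta u+(h+V)u=0$ with $V$ real, then
\begin{equation}\label{hopf}
\bar\partial\omega=\tfrac12\partial(h^2)+V\partial h.
\end{equation}
Fix a nonzero $\chi\ge0$ in $C_c^\infty(1,2)$ and set $V_\xi(x)=\chi(r)\,\xi\cdot x$ for $\xi\in\C$. Then
\begin{equation}\label{force0}
-\int V_\xi\,\partial h_0=c\,\bar\xi,\qquad c>0.
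\end{equation}

\begin{lemma}\label{liou}
Let $v$ be a bounded solution of $\Delta v+h_0v-2(U_1\cdot v)U_1+V_\xi U_1=0$ in $\R^2$, with $v(0)=0$ and $\nabla v\to0$ at infinity. Then $\xi=0$ and $v\in\R\,iU_1$.
\end{lemma}

\begin{proof}
Testing with $\partial_1U_1$, $\partial_2U_1$ and using \eqref{force0} gives $\xi=0$. The bounded kernel of the linearized operator is spanned by $iU_1$, $\partial_1U_1$, $\partial_2U_1$ \cite[Ch.~3]{PaRi}. The condition $v(0)=0$ removes the translations.
\end{proof}

Let $\Omega=B_\Lambda$ with $\Lambda\ge2L$. Finitely many points $a_j\in B_{\Lambda/2}$ form an \emph{$L$-sparse} configuration if their mutual distances are at least $L$ and every disc of radius $r\ge1$ contains at most $4r^{1/10}$ of them. Constants will never depend on $\Lambda$ or on the number of points. Set
$$\delta(x)=\min_j\jb{x-a_j},\qquad Q(x)=\sum_j\jb{x-a_j}^{-1}.$$
Dyadic summation gives $\delta^{-1}\le Q\le C\delta^{-9/10}$, and $Q\le\jb{x-a_j}^{-1}+CL^{-9/10}$ in $B_{L/2}(a_j)$. In particular $Q^3\le C\sum_j\jb{x-a_j}^{-27/10}$, whence
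\begin{equation}\label{conv}
\int\jb{x-y}^{-2}Q^3(y)\,dy\le C\sum_j\jb{x-a_j}^{-2}\le C\,\frac{Q(x)}{\delta(x)}.
\end{equation}

We need two linear estimates. The Green function of a disc satisfies $|\nabla_x\nabla_yG|\le C|x-y|^{-2}$. Hence, if $\Delta\psi=\dv X$ in $\Omega$ and $\psi=0$ on $\partial\Omega$,
\begin{equation}\label{L1}
|\nabla\psi(x)|\le C\|X\|_{C^1(\Omega\cap B_{1/2}(x))}+C\int_\Omega\jb{x-y}^{-2}|X(y)|\,dy.
\end{equation}
Next let $-\Delta g+bg=f$ in $\Omega\cap B_r(x)$, with $b\ge\frac12$ and $g=0$ on $\partial\Omega\cap B_r(x)$. The barrier $\sum_l\cosh\frac{y_l-x_l}2$ gives
\begin{equation}\label{L2}
|g(x)|\le2\sup|f|+Ce^{-r/4}\sup|g|.
\end{equation}
We normally take $r=\delta(x)/2$. All pointwise bounds below, away from the zeroes, involve weights which vary by a bounded factor on unit discs. Local elliptic estimates for the displayed equations then give the same bounds for any fixed number of derivatives. We use this without further mention.

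Given $n_j=\pm1$, let $\Theta=\sum_jn_j\theta(x-a_j)$. We look for $u$ and $\xi_j\in\C$ such that
\begin{equation}\label{pin}
\left\{\begin{array}{l}
\Delta u+(h+V)u=0\ \hbox{ in }\Omega,\qquad V=\sum_jV_{\xi_j}(x-a_j),\\[2pt]
u=e^{i\Theta}\ \hbox{ on }\partial\Omega,\qquad u(a_j)=0\ \hbox{ for all }j.
\end{array}\right.
\end{equation}

\begin{proposition}\label{pinned}
Consider a continuous family of $L$-sparse configurations and radii $\Lambda$, parametrized by a convex set. For $L$ large, \eqref{pin} has a continuous family of solutions such that:
\begin{enumerate}
\item[(a)] $c\min\{1,\delta-1\}\le|u|\le2$. As $L\to\infty$, $\xi_j\to0$ and $u(a_j+\cdot)\to U_{n_j}$ in $C^\infty_{loc}$ up to a phase, uniformly in $j$ and in the configuration.
\item[(b)] Where $\delta\ge2$,
$$|h|\le CQ^2,\qquad|\nabla\varphi|\le CQ,\qquad|\nabla\varphi-\nabla\Theta|\le C\sum_j\jb{x-a_j}^{-2}.$$
\end{enumerate}
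\end{proposition}

\begin{proof}
\emph{Step 1: a homotopy.} Near $a_j$ write $\Theta=n_j\theta(x-a_j)+\Theta_j$, and let $\zeta_j=\zeta(L^{-1/4}|x-a_j|)$. In $B_{L^{1/4}}(a_j)$ set
$$\rho^0=1-\zeta_j+\zeta_jS(|x-a_j|),\qquad\varphi^0=\Theta-\zeta_j(\Theta_j-\Theta_j(a_j)),$$
$$Y=(\rho^0)^2\nabla\big(\varphi^0-n_j\theta(x-a_j)\big)-\nabla\Theta_j.$$
Elsewhere set $\rho^0=1$, $\varphi^0=\Theta$, $Y=0$. Let $u^0=\rho^0e^{i\varphi^0}$ and $E=\hbox{Re}(\Delta u^0/u^0)+1-|u^0|^2$. Then $|E|\le CQ^2$, and $|Y|\le CQ^3$ because $|\nabla\Theta_j|\le CL^{-9/10}$. Both $E$ and $\dv Y$ vanish in the discs $B_{L^{1/4}/2}(a_j)$. Replace the equation in \eqref{pin} by
$$\Delta u+(h+V)u=\beta\,(E+i\rho^{-2}\dv Y)\,u,\qquad0\le\beta\le1.$$
For $\beta=1$ it has the solution $(u^0,0)$. Away from the zeroes it reads
\begin{equation}\label{polar}
\dv(\rho^2\nabla\varphi)=\beta\dv Y,\qquad\big(-\Delta+\rho(1+\rho)\big)(1-\rho)=\rho\,(|\nabla\varphi|^2+\beta E-V).
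\end{equation}

Fix $R_0$ and $M>3$ with $S(R_0-1)>\frac34$ and $2\jb x|\nabla U_1|<M$. Call a solution \emph{admissible} if
$$|\xi_j|<\xi_*,\qquad|u|<2,\qquad|\nabla u|<MQ,\qquad|u|>\tfrac12\ \hbox{ where }\delta\ge R_0,$$
and $u$ has degree $n_j$ on $\partial B_{R_0}(a_j)$. The constant $\xi_*$ is chosen in the next step. The solution $(u^0,0)$ is admissible.

\emph{Step 2: a priori bounds.} Suppose that these inequalities hold in the non-strict sense. By \eqref{polar} and \eqref{L2}, $|h|\le CQ^2$. As $L\to\infty$, any limit of $(u(a_j+\cdot),\xi_j)$ solves $\Delta u+(h+V_\xi)u=0$ in $\R^2$. It vanishes at $0$, has degree $n_j$, and satisfies $|\nabla u|^2+|h|\le C\jb x^{-2}$. Integrating \eqref{hopf} gives $\int V_\xi\partial h=0$.

If $\xi=0$, such a solution is $U_{n_j}$ up to a phase \cite{Mir}. By compactness, if $\xi_*$ is small, any such solution has $h$ so close to $h_0$ in $C^1(B_2)$ that \eqref{force0} forces $\xi=0$. This proves (a).

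The function $\psi=\varphi-\Theta$ is single-valued and vanishes on $\partial\Omega$. It belongs to $W^{1,p}$ for $p<2$, and
\begin{equation}\label{psi}
\Delta\psi=\dv(h\nabla\varphi+\beta Y).
\end{equation}
The vector field is $O(Q^3)$, apart from singularities $O(|x-a_j|^{-1})$. So (b) follows from \eqref{conv} and \eqref{L1}. In particular $|\nabla u|\le3Q$ and $|h|\le\frac14$ where $\delta$ exceeds a fixed constant. Together with (a), this shows that the solution is admissible.

\emph{Step 3: nondegeneracy.} Let $(v,\dot\xi)\ne0$ be in the kernel of the linearized problem at an admissible solution, and write $v=u(\dot\rho/\rho+i\dot\varphi)$. Since $v=0$ on $\partial\Omega$, we can normalize
$$\max_j\Big(|\dot\xi_j|+\inf_{\gamma\in\R}\|v-i\gamma u\|_{C^1(B_3(a_j))}\Big)+\sup_{\delta\ge2}\Big(\frac{|\nabla\dot\varphi|}{Q}+\frac{|\dot\rho|}{Q^2}\Big)=1.$$
As $v(a_j)=0$, we have $|\nabla\dot\varphi|\le C|x-a_j|^{-1}$ near $a_j$. Linearizing \eqref{psi} and \eqref{polar} gives
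$$\Delta\dot\varphi=\dv(h\nabla\dot\varphi-2\rho\dot\rho\nabla\varphi),\qquad(-\Delta+3\rho^2-1+|\nabla\varphi|^2+\beta E)\dot\rho=-2\rho\nabla\varphi\cdot\nabla\dot\varphi,$$
the second equation holding where $\delta\ge3$. By \eqref{conv}--\eqref{L2}, $|\nabla\dot\varphi|\le CQ/\delta$ and $|\dot\rho|\le CQ^2/\delta$. Hence a fixed part of the norm is carried within bounded distance of some $a_j$. If this happened for a sequence $L\to\infty$, we could subtract a multiple of $iu$ and pass to the limit around $a_j$, contradicting Lemma \ref{liou}.

The linearized problem is Fredholm of index zero, so it is invertible. By Step 2 and the implicit function theorem, the admissible solutions form a finite covering of the convex set of all parameters, including $\beta$. The section $(u^0,0)$ therefore extends from $\beta=1$ to $\beta=0$.
\end{proof}

Define the force on the $j$-th vortex by $F_j=-\frac1\pi\int V_{\xi_j}(x-a_j)\,\partial h$. By (a) and \eqref{force0}, $|F_j|$ is comparable to $|\xi_j|$. Let $D=B_r(a)\subset\Omega$ with $\delta\ge3$ on $\partial D$. Since $\omega=-w^2+O(Q^4)$ there, integrating \eqref{hopf} against $1$ and $x-a$ gives
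\begin{align}
\frac1{2\pi i}\oint_{\partial D}w^2dx&=\sum_{a_j\in D}F_j+O\big(r\max_{\partial D}Q^4\big),\label{res0}\\
\frac1{2\pi i}\oint_{\partial D}(x-a)w^2dx&=\frac1{2\pi}\int_Dh^2+\sum_{a_j\in D}\big[(a_j-a)F_j+O(|F_j|)\big]+O\big(r^2\max_{\partial D}Q^4\big).\label{res1}
\end{align}

\section{The second correlation term}
For solutions of $\Delta u+(h+V)u=0$ we have $|\omega|^2=|\nabla u|^4-4J^2$ and $|\nabla u|^2=h-h^2-\frac12\Delta h+V\rho^2$. Therefore
\begin{equation}\label{ident}
h^2+\tfrac14h^4-|\omega|^2=\K(u)+\tfrac12\Delta(h^2)+O(|V|),
\end{equation}
where
$$\K(u)=2h^3-|\nabla h|^2+4J^2-\big(\tfrac12\Delta h+h^2\big)^2+\tfrac14h^4.$$
For $U_1$, equation \eqref{hopf} and Plancherel's theorem give $\int|\omega|^2=\frac14\int h^4$. Thus $\int\K(U_1)=2\pi$ by \eqref{quant}. The advantage of $\K$ over $h^2$ is that it decays like $r^{-6}$ instead of $r^{-4}$.

\begin{proposition}\label{second}
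Along a sequence $R\to\infty$, let $u$ solve $\Delta u+(h+V_\xi)u=0$ in $B_{2R}$, with $u(0)=0$, $\xi\to0$ and $u\to U_1$ in $C^\infty_{loc}$. Assume that
$$|h|+\Big|w-\frac1x-g\Big|\le\frac C{r^2}\qquad\hbox{for }1\le r\le2R,$$
where $g$ is holomorphic in $B_{2R}$ and $|g(x)|\le CR^{-2}\jb x$. Then $|\xi|\le CR^{-2}$,
\begin{equation}\label{Xsmall}
|h\nabla\varphi-h_0\nabla\theta|\le CR^{-2}r^{-1}\quad\hbox{in }B_R,
\end{equation}
and
\begin{equation}\label{exp}
\int\zeta(2r/R)\,\K(u)=2\pi+36\pi|g'(0)|^2\ln R+O(R^{-4}).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the distance from $U_1$.} Set $\vartheta=\varphi-\theta$, $f=\rho-S$, $\eta=h-h_0$ and
$$X=h\nabla\varphi-h_0\nabla\theta=\eta\nabla\varphi+h_0\nabla\vartheta.$$
Then $\Delta\vartheta=\dv X$ and, with $\mathcal L=-\Delta+r^{-2}+3S^2-1$,
\begin{equation}\label{feq}
\mathcal Lf=-\rho\,(2\nabla\theta\cdot\nabla\vartheta+|\nabla\vartheta|^2)-3Sf^2-f^3+V_\xi\rho.
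\end{equation}
Let $H$ be harmonic in $B_R$ and equal to $\vartheta$ on $\partial B_R$. By \eqref{L1}, $|\nabla(\vartheta-H)|\le Cr^{-2}$ for $r\ge1$. The maximum principle then gives $2i\partial H=g+O(R^{-2})$ in $B_R$. So in $B_{3R/4}$
\begin{equation}\label{H}
2i\partial H=b+sx+O(R^{-3}r^2),\qquad b=O(R^{-2}),\quad s=g'(0)+O(R^{-3}).
\end{equation}
Define
$$\n=|\xi|+\inf_\gamma\|e^{-i\gamma}u-U_1\|_{C^1(B_3)}+\sup_{2\le r\le2R}\big(r^{-1}|\nabla\vartheta|+|f|\big).$$
The range $r\ge R/2$ contributes $O(R^{-2})$. Since $|X|\le C\n/r$, estimates \eqref{L1} and \eqref{L2} give, for $2\le r\le R$,
\begin{equation}\label{first}
|\nabla(\vartheta-H)|\le C\n r^{-1}\ln r,\qquad|f|\le CR^{-2}+C\n r^{-2}\ln r.
\end{equation}
Hence $|X|\le CR^{-2}r^{-1}+C\n r^{-3}\ln r$ there. A second use of \eqref{L1} yields $|\nabla\vartheta|\le CR^{-2}r+C\n r^{-2}$.

Suppose that $\n R^2\to\infty$ along a subsequence. Then a fixed part of $\n$ is carried by a fixed disc. For the optimal $\gamma$, the pair $(e^{-i\gamma}u-U_1,\xi)/\n$ has a limit which contradicts Lemma \ref{liou}. So $\n\le CR^{-2}$, which proves the bound on $\xi$ and \eqref{Xsmall}.

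From now on $r\le R/2$. Let $p=2\nabla\theta\cdot\nabla H+|\nabla H|^2$. For $r\ge2$, \eqref{feq} and \eqref{first} give $(-\Delta+2)(f+p/2)=O(R^{-2}r^{-2}\ln r)$. Thus $\eta=p+O(R^{-2}r^{-2}\ln r)$ by \eqref{L2}. In view of \eqref{H}, for $r\ge2$ and $l=0,1$,
\begin{equation}\label{eta}
\big|\nabla^l\big(\eta-2\,\hbox{Re}(se^{2i\theta})\big)\big|\le\frac C{R^2r^l}\Big(\frac{\ln r}r+\frac rR\Big),\qquad|\Delta\eta|\le\frac{C\ln r}{R^2r^2}.
\end{equation}

\emph{Step 2: the angular mean.} Denote means over circles centered at $0$ by $[\,\cdot\,]$, and let
$$G=[\,|\nabla H|^2]=|b|^2+|s|^2r^2+O(R^{-6}r^4).$$
The terms $S\nabla\theta\cdot\nabla\vartheta$ and $V_\xi S$ have mean zero. For $r\le2$ we have $|f|\le CR^{-2}r$ and $|\nabla\vartheta|\le CR^{-2}/r$. Averaging \eqref{feq} and using \eqref{first}, we get
$$\mathcal L[f]=-G+O\big(R^{-4}(r^{-1}+r^{1/2})\big).$$
Since $\mathcal LS=2S^3$, we also have $\mathcal L(SG/2)=G+O(R^{-4})$. The function $[f]+SG/2$ vanishes at $0$, and it is $O(R^{-4}\ln R)$ at $r=R/2$ by Step 1. For a large constant $A$,
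$$\mathcal L\big(AS+(1+r^2)^{1/4}\big)\ge c\,(r^{-2}+r^{1/2}).$$
Comparison with this positive supersolution gives $[f]+SG/2=O(R^{-4}\jb x^{1/2})$. As $\eta=-2Sf-f^2$,
\begin{equation}\label{mean}
[\eta]=|s|^2r^2+O\big(R^{-4}\jb x^{1/2}+R^{-6}r^4\big).
\end{equation}

\emph{Step 3: the expansion.} Let $J_0=\det\nabla U_1=O(\jb x^{-4})$. From $J=-\frac12\nabla h\wedge\nabla\varphi$ we obtain
$$|J-J_0|\le CR^{-2}\jb x^{-2},\qquad[J-J_0]=-\frac{[\eta]'}{2r}+O(R^{-4}).$$
Expand $\K(u)$ in $\eta$ and $J-J_0$, and integrate against $\zeta(2r/R)$. The term of order zero gives $2\pi+O(R^{-4})$.

The linear terms only involve angular means. Integrate them by parts; derivatives of the cut-off cost $O(R^{-4})$. The coefficient of $[\eta]$ is
$$6h_0^2+2\Delta h_0+O(\jb x^{-6}),$$
which is bounded and equals $14r^{-4}+O(r^{-6})$ for large $r$. By \eqref{mean}, the linear terms give $28\pi|s|^2\ln R+O(R^{-4})$.

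By \eqref{eta}, the mean of $6h_0\eta^2-|\nabla\eta|^2$ is $(12-8)|s|^2r^{-2}$ for $r\ge2$, up to an error with integral $O(R^{-4})$. This gives $8\pi|s|^2\ln R+O(R^{-4})$. All remaining terms are $O(R^{-4}\jb x^{-3}+R^{-6})$ pointwise. Adding up, we obtain \eqref{exp}.
\end{proof}

Vortices of degree $-1$ are treated by conjugation. Two complements will be needed. First, suppose that (b) holds, and consider points where $\delta$ is large, $Q\le C/\delta$ and $\dist(x,\partial\Omega)\ge\ln^2\delta$. There $\nabla\varphi=\nabla\Theta+O(\delta^{-2})$. So \eqref{polar} and \eqref{L2} give $h=|\nabla\Theta|^2+O(\delta^{-3})$. It follows that $|\nabla h|+|\Delta h|\le C\delta^{-3}$ and
\begin{equation}\label{far}
\K(u)=O(\delta^{-6}).
\end{equation}
Second, the configuration \eqref{model} satisfies
\begin{equation}\label{sums}
\Big|\sum_{p\ne q}\frac{\sigma_p}{(e_q-e_p)^2}\Big|=\begin{cases}0,&q=0,\\2/3,&q\ge1,\end{cases}\qquad
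\kappa_q:=3\sigma_q\sum_{p\ne q}\frac{\sigma_p}{(e_q-e_p)^3}=\begin{cases}9,&q=0,\\-3,&q\ge1.\end{cases}
\end{equation}
Take four vortices at $a+\lambda(e_q+o(1))$, of degrees $\pm\sigma_q$. Suppose that Proposition \ref{second} applies to each with $R=|\lambda|/4$, and that $g'(0)$ is produced by the other three up to $o(|\lambda|^{-2})$. Then $\sum|g'(0)|^2\sim\frac43|\lambda|^{-4}$, and the four integrals \eqref{exp} add up to
\begin{equation}\label{four}
8\pi\big(1+\tau(|\lambda|)+o(\tau(|\lambda|))\big).
\end{equation}

\section{The infinite cluster}
Fix $N\ge3$. Throughout this section $L\to\infty$, and \emph{all estimates are uniform in $N$}. Set
$$\ep_*=\tau(L)^{1/3},\qquad\alpha_L=\frac{\ln4}{\ln(1/\ep_*)}\to0.$$

A \emph{node} is a word $\nu$ of length at most $N$ in the letters $0,1,2,3$. Its height $m$ is $N$ minus its length, its children are the words $\nu q$, and its parent is $\nu'$. The nodes $j$ of height zero are the leaves, and they label the vortices. We write $j\prec\nu$ if $j$ begins with $\nu$. Set
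$$n_\emptyset=2^N,\qquad n_{\nu q}=\tfrac12\sigma_qn_\nu,\qquad\kappa_{\nu q}=\kappa_q,$$
$$\mathcal Y=\Big\{y\in\C^4:\ \sum_q\sigma_qy_q=\sum_q\bar e_qy_q=0\Big\}.$$
The parameters are a shape $y_\nu\in\mathcal Y$ for each node with $m\ge1$, and a ratio $t_\nu\in\C$ for each node with $1\le m<N$. They range in the convex set
$$\mathcal P=\big\{|y_\nu|<\tfrac1{100},\quad0<|t_\nu|<\ep_*,\quad|\arg(\kappa_\nu t_\nu)|<\tfrac\pi6\big\}.$$
They determine centers and scales by
$$a_\emptyset=0,\qquad a_{\nu q}=a_\nu+\lambda_\nu(e_q+y_{\nu,q}),\qquad\lambda_\nu=t_\nu\lambda_{\nu'},$$
where $\lambda_\emptyset>0$ is chosen so that the least $|\lambda_\nu|$ at height one equals $L$. Define
$$T_j=\tau(|\lambda_{j'}|),\qquad T_\nu=4^{-m}\sum_{j\prec\nu}T_j,\qquad\ep_\nu=T_\nu^{1/3}\le\ep_*.$$
Finally let $\ell_\nu=|\lambda_{\nu'}|$ for $\nu\ne\emptyset$, let $\ell_\emptyset=\Lambda=\lambda_\emptyset/\ep_\emptyset$, and let $D_\nu=B_{\ell_\nu/4}(a_\nu)$.

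The leaves of $\nu$ lie within $1.1|\lambda_\nu|$ of $a_\nu$. Leaves of different children are at least $0.9|\lambda_\nu|$ apart, and $|\lambda_\nu|\ge L\ep_*^{1-m}$. Looking at the lowest common ancestor, we see that
\begin{equation}\label{count}
\hbox{a disc of radius $r\ge1$ contains at most $4r^{\alpha_L}$ leaves.}
\end{equation}
So the leaves are $L/2$-sparse, and Proposition \ref{pinned} gives solutions depending continuously on $\mathcal P$. Summing over the ancestors of $\nu$, we also get
\begin{equation}\label{Qnu}
Q\le C4^m/\delta\qquad\hbox{in }B_{\ell_\nu/2}(a_\nu).
\end{equation}

We will find the right parameters in
$$\mathcal Z=\big\{(y,t)\in\mathcal P:\ |y_\nu|\le\ep_\nu^{6/5},\quad|\kappa_\nu t_\nu^3-T_\nu|\le\tfrac12T_\nu\big\}.$$
On this set $T_\nu/18\le|t_\nu|^3\le T_\nu/2$. The numbers $T_\nu$ may vary widely over the tree, but neighbours are comparable.

\begin{lemma}\label{harnack}
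On $\mathcal Z$ we have $T_{\nu'}/9\le T_\nu\le4T_{\nu'}$ and $\ell_\nu\ge\ep_\nu^{-m-3/4}$. If $m\ge1$, then $|\lambda_\nu|\ge\ep_\nu^{-m+1/4}$.
\end{lemma}

\begin{proof}
Suppose that two siblings of positive height satisfy $T_\mu>9T_\nu$. Then $|t_\mu|>|t_\nu|$, so $|\lambda_\mu|>|\lambda_\nu|$. Replace $\mu$ by a child with the largest $T$, and $\nu$ by a child with the smallest. All three inequalities persist. At height one they contradict the fact that $\tau$ decreases. Since $T_{\nu'}$ is the average over its children, the first claim follows.

Now descend from $\nu$, always choosing a child with the smallest $T$. Every ratio met is at most $\ep_\nu$. At height one $|\lambda|^{-4}\le\tau(|\lambda|)\le\ep_\nu^3$. This gives the bounds on $\lambda_\nu$ and $\ell_\nu$.
\end{proof}

Some leaf has $T_j=\tau(L)$. Hence $T_\nu\ge36^{-N}\tau(L)$ for all $\nu$, and $\mathcal Z$ is compact.

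\medskip\noindent To write the reduced equations, let
$$f_q(y)=\sum_{p\ne q}\frac{\sigma_p}{e_q+y_q-e_p-y_p},\qquad q=0,\dots,3.$$
The space $\mathcal Y$ is spanned by $y^1=(3,1,1,1)$ and $y^2=(0,\bar e_1,\bar e_2,\bar e_3)$. One computes
$$f(0)=0,\qquad f'(0)y^1=-2(0,e_1,e_2,e_3),\qquad f'(0)y^2=(3,1,1,1).$$
So the linear map $P:\C^4\to\mathcal Y$ given by
$$Pv=-\tfrac16\Big(\sum_q\bar e_qv_q\Big)y^1+\tfrac16(3v_0-v_1-v_2-v_3)\,y^2$$
satisfies $Pf(y)=y+O(|y|^2)$ on $\mathcal Y$. Its kernel is spanned by $(1,1,1,1)$ and $y^2$. Evaluating on these two vectors shows that, for small $y$,
\begin{equation}\label{ker}
|v|\le C\Big|\sum_q\sigma_qv_q\Big|+C\Big|\sum_q\sigma_q(e_q+y_q)v_q\Big|\qquad\hbox{if }Pv=0.
\end{equation}
Set
$$G_\nu=\sum_{j\prec\nu}F_j,\qquad M_\nu=\sum_{j\prec\nu}(a_j-a_\nu)F_j,\qquad A_\nu=\frac{2\lambda_\nu}{n_\nu^2}\,P\big((\sigma_qG_{\nu q})_q\big).$$

\begin{proposition}\label{reduced}
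On $\mathcal Z$ we have $A_\nu=y_\nu+o(\ep_\nu^{6/5})$ for $m\ge1$. If all $A_\nu$ vanish, then
$$n_\nu^{-2}M_\nu=\kappa_\nu t_\nu^3-T_\nu+o(T_\nu)\qquad\hbox{for }1\le m<N.$$
If these $M_\nu$ vanish too, then $|F_j|\le C^N\ep_*^{N-1}$ for all $j$.
\end{proposition}

\begin{proof}
We evaluate \eqref{res0} and \eqref{res1} on $D_\nu$. We drop the index from $n_\nu$, $\ell_\nu$, $\ep_\nu$, and write $z=x-a_\nu$. Split
$$w=w_\nu^{in}+w_\nu^{out}+\tilde w,\qquad w_\nu^{in}=\sum_{j\prec\nu}\frac{n_j}{x-a_j},\quad w_\nu^{out}=\sum_{j\not\prec\nu}\frac{n_j}{x-a_j},\quad\tilde w=2i\partial\psi.$$
By convention $\lambda_j=0$ for leaves and $\kappa_\emptyset t_\emptyset^3=0$.

\emph{Step 1: point vortices.} Replacing the pole $n_\mu/(x-a_\mu)$ by the four poles of the children of $\mu$ adds
$$\frac{n_\mu}2\sum_{l\ge2}\frac{\lambda_\mu^l}{(x-a_\mu)^{l+1}}\sum_q\sigma_q(e_q+y_{\mu,q})^l.$$
The term $l=1$ is absent by the definition of $\mathcal Y$. The inner sum is $O(|y_\mu|)$ for $l=2$, and $3+O(|y_\mu|)$ for $l=3$. The proper descendants of $\nu$ contribute a geometric series of size $O(\ep^4|n|/\ell)$. Hence
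\begin{equation}\label{in}
w_\nu^{in}=\frac nz+\frac{3n\lambda_\nu^3}{2z^4}+o\Big(\frac{\ep^3|n|}\ell\Big)\qquad\hbox{for }|z|\ge\ell/4.
\end{equation}
Apply this to the siblings of a node $\mu$ and of its ancestors. It gives $|w_\mu^{out}|\le C|n_\mu|/\ell_\mu$ in $B_{\ell_\mu/2}(a_\mu)$. For $\nu=\mu q$ and $x\in D_\nu$, Cauchy's estimate then yields
\begin{equation}\label{out}
w_\nu^{out}(x)=\frac{n_\mu}2\sum_{p\ne q}\frac{\sigma_p}{x-a_{\mu p}}+w_\mu^{out}(a_\mu)+O\Big(\frac{\ep^2|n|}\ell\Big).
\end{equation}
At $x=a_\nu$ the first term is $n_\mu f_q(y_\mu)/(2\lambda_\mu)$. In particular
\begin{equation}\label{outsmall}
|w_\nu^{out}(a_\nu)|\le C\ep|n|/\ell.
\end{equation}
By \eqref{in}, \eqref{out} and \eqref{sums}, the formulas
\begin{align}
\frac1{2\pi i}\oint_{\partial D_\nu}w^2dx&=2n\,w_\nu^{out}(a_\nu)+o(\ep^{6/5}n^2/\ell),\label{R0}\\
\frac1{2\pi i}\oint_{\partial D_\nu}z\,w^2dx&=n^2\big(1+\kappa_\nu t_\nu^3+o(\ep^3)\big)\qquad(m\ge1)\label{R1}
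\end{align}
hold with $w_\nu^{in}+w_\nu^{out}$ in place of $w$.

\emph{Step 2: the correction $\tilde w$.} We show that \eqref{R0} and \eqref{R1} hold for $w$ itself. By (b), \eqref{Qnu} and Lemma \ref{harnack}, on $\partial D_\nu$
\begin{equation}\label{crude}
\ell|\tilde w|/|n|\le C2^m/\ell\le C2^m\ep^{m+3/4}.
\end{equation}
This suffices when $m\ge3$.

Let $m\le2$. In \eqref{psi} we may replace $h\nabla\varphi$ by the field $X$ obtained by subtracting $n_j(h_0\nabla\theta)(x-a_j)$ in each disc $B_{\ell_j/8}(a_j)$, because the subtracted fields are divergence-free. By (a), (b) and \eqref{outsmall}, Proposition \ref{second} applies at every leaf, with $R=\ell_j/4$ and $g=n_jw_j^{out}(a_j+\cdot)$; note that $\ep_j\le1/\ell_j$. Use \eqref{Xsmall} in these discs and $|X|\le C\delta^{-3}$ outside. This gives
$$\int_{D_{\nu'}}|X|\le C\sum_{j\prec\nu'}\ell_j^{-1}\le C\ep^{3/4}.$$
The complement of $D_{\nu'}$ contributes $O(\ell_{\nu'}^{-2})=O(\ep^2\ell^{-2})$ to \eqref{L1}. So on $\partial D_\nu$
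$$\ell|\tilde w|\le C\ep^{3/4}\ell^{-1}+C\ell^{-2}\ln\ell\le C\ep^{m+3/2}|\ln\ep|.$$
This proves \eqref{R0}, and also \eqref{R1} for $m=2$.

For $m=1$, split $X$ according to $|z|<\ell/8$, $\ell/8\le|z|\le\ell/2$ and $|z|>\ell/2$. Since $\int_{|z|<\ell/8}|z||X|\le C\ln\ell$, Green's representation gives, on $\partial D_\nu$,
$$\tilde w=\frac p{z^2}+\hbox{(a function holomorphic in $\overline{D_\nu}$)}+O(\ell^{-3}\ln\ell),\qquad|p|\le C\ep^{3/4}.$$
Moreover $z(w_\nu^{in}+w_\nu^{out})=n+zw_\nu^{out}+O(\ep^3)$. So $\tilde w$ changes the left-hand side of \eqref{R1} by $2p\,w_\nu^{out}(a_\nu)+o(\ep^3)$. By \eqref{outsmall} the first term is $O(\ep^{7/2})$. Thus \eqref{R1} holds for $m=1$.

The terms $\ell\max Q^4$ and $\ell^2\max Q^4$ in \eqref{res0} and \eqref{res1} have relative size at most $C64^m\ep^{2m+3/2}$. They are absorbed by the errors in \eqref{R0} and \eqref{R1}. In particular $G_\nu$ equals the right-hand side of \eqref{R0}. Apply this to the four children of a node and use \eqref{out}. Since $P$ annihilates constants,
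$$A_\nu=Pf(y_\nu)+o(\ep^{6/5})=y_\nu+o(\ep^{6/5}).$$
At the root $w_\emptyset^{out}=0$, so \eqref{crude} also gives $|G_\emptyset|\le C4^NT_\emptyset/\Lambda$.

\emph{Step 3: the potential energy.} Let $m=1$ and $\hat\zeta=\zeta(4|z|/\ell)$. By \eqref{hopf}, the function
$$\Gamma=\bar\partial(\hat\zeta\omega)-\tfrac12\partial(\hat\zeta h^2)$$
is supported in $D_\nu$, has integral zero, and equals $V\partial h+O(\ell^{-3})$ there. Let $\Xi=\frac1{\pi x}*\Gamma$. Plancherel's theorem gives $\|\hat\zeta\omega-\Xi\|_2=\frac12\|\hat\zeta h^2\|_2$. For $|z|\le\ell$,
$$|\Xi|\le C\ell^{-2}+C\sum_{j\prec\nu}|\xi_j|\jb{x-a_j}^{-1},$$
and $\Xi$ decays quadratically beyond. We have $|\omega|\le C\delta^{-2}$ in $D_\nu$, and $|\xi_j|\ln\ell\le C$ by Proposition \ref{second}. Hence
$$\int\hat\zeta^2\big(|\omega|^2-\tfrac14h^4\big)=O\Big(\ell^{-2}\ln\ell+\sum_{j\prec\nu}|F_j|\Big).$$
Also $\int_{D_\nu}(1-\hat\zeta^2)h^2=O(\ell^{-2})$, and $\ell^{-2}\ln\ell=o(T_\nu)$. Together with \eqref{ident}, \eqref{far} and \eqref{four}, this proves the case $m=1$ of
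\begin{equation}\label{pot}
\frac1{2\pi}\int_{D_\nu}h^2=n^2\big(1+T_\nu+o(T_\nu)\big)+O\Big(\sum_{j\prec\nu}|F_j|\Big).
\end{equation}
If $m\ge2$, then (b), \eqref{Qnu} and Lemma \ref{harnack} give
$$\int_{D_\nu\setminus\bigcup_qD_{\nu q}}h^2\le C\,256^m|\lambda_\nu|^{-2}\le C\,n^2T_\nu\,64^m\ep_*^{2m-7/2}.$$
Both $n_\nu^2$ and $n_\nu^2T_\nu$ are additive over children, and $\sum_{m\ge2}64^m\ep_*^{2m-7/2}\to0$. So \eqref{pot} holds uniformly for all $m\ge1$.

\emph{Step 4: absorbing the forces.} Let $K=\max_j|F_j|/T_j$. By \eqref{res1}, \eqref{R1} and \eqref{pot},
\begin{equation}\label{M}
n_\nu^{-2}M_\nu=\kappa_\nu t_\nu^3-T_\nu+(o(1)+O(K))\,T_\nu\qquad(m\ge1).
\end{equation}
Assume that all $A_\nu$ vanish. Then \eqref{ker} gives
\begin{equation}\label{rec}
|G_{\nu q}|\le C|G_\nu|+\frac C{|\lambda_\nu|}\Big|M_\nu-\sum_pM_{\nu p}\Big|.
\end{equation}
Iterate this from the root to a leaf $j$. The ancestor of $j$ of height $m$ has $T\le9^mT_j$ and $|\lambda|\ge L\ep_*^{1-m}$. Using \eqref{M} and the bound on $G_\emptyset$, we obtain
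$$|F_j|\le(1+K)\frac{T_j}L\sum_{m\ge1}C^m\ep_*^{m-1}.$$
Thus $K\le C/L$, and \eqref{M} is the required expansion. If $M_\nu=0$ for all $\nu\ne\emptyset$, only the root contributes to the iteration of \eqref{rec}. Then $|F_j|\le C^N/\lambda_\emptyset\le C^N\ep_*^{N-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider on $\mathcal Z$ the three continuous maps
$$(A_\nu,\ n_\nu^{-2}M_\nu),\qquad(A_\nu,\ \kappa_\nu t_\nu^3-T_\nu),\qquad(y_\nu,\ \kappa_\nu t_\nu^3-T_\nu),$$
with first components indexed by $m\ge1$ and second components by $1\le m<N$. By Proposition \ref{reduced}, the linear homotopies between consecutive maps have no zero on $\partial\mathcal Z$. So the three maps have the same Brouwer degree.

All zeroes in $\mathcal P$ of the last map lie in $\mathcal Z$. In the definition of $T_\nu$ replace $\tau$ by $(1-\beta)\tau+\beta\tau(L)$, with $0\le\beta\le1$. The comparison of siblings in Lemma \ref{harnack} uses only that this function is nonincreasing. So the zeroes satisfy $36^{-N}\tau(L)\le T_\nu\le\tau(L)$ and stay in a compact subset of $\mathcal P$. For $\beta=1$ the map is $(y_\nu,\kappa_\nu t_\nu^3-\tau(L))$, which has degree one. Hence the first map has a zero.

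Fix $L$ large. For each $N$ we have found a solution $u_N$ of \eqref{pin} with $\max_j|\xi_j|\le C^N\ep_*^{N-1}$, and this bound tends to $0$ as $N\to\infty$. Translate $u_N$ so that a node of height one with $|\lambda_\nu|=L$ is centered at the origin. The domains exhaust $\R^2$, and a subsequence converges in $C^\infty_{loc}$ to a solution $U$ of \eqref{GL}. By (a), its zeroes are exactly the limits of the leaves, and they are nondegenerate.

The ancestor of height $m$ of the chosen node has $T\ge4^{-m}\tau(L)$. Since $|t|^3\ge T/18$, its scale is bounded in terms of $m$ and $L$ only. So all its $4^m$ leaves survive in the limit. This proves (ii) and (iii), and shows that the potential energy is infinite.

Now define $\delta$ through the zeroes of $U$. By (b) and \eqref{count},
$$|\nabla U|^2+\big|1-|U|^2\big|\le C\delta^{2\alpha_L-2}.$$
Using \eqref{count} again, $\mathcal E(U,B_R(x))\le CR^{3\alpha_L}$. This gives (i) once $3\alpha_L\le\alpha$. For (iv), let $\Sigma$ be the union of the intervals with center $|a|$ and radius $|a|^{\alpha_L}$, over the zeroes $a$. Then $|\Sigma\cap(0,R)|\le CR^{2\alpha_L}$, and $\delta(x)\to\infty$ as $|x|\to\infty$ with $|x|\notin\Sigma$.

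Finally, the cluster of height one containing a zero consists of that zero and the three nearest ones. It determines $|\lambda_\nu|=\frac13|\sum_q\bar e_qa_{\nu q}|$, and the minimum of these numbers is $L$. So the zero set determines $L$.
\end{proof}

\section{The problem in the disc}
We prove Theorem \ref{disc}. Let $u(x)=u_k(x/k)$ in $\Omega=B_k$. Then $|u|\le1$ and the derivatives of $u$ are uniformly bounded. Integrating \eqref{hopf} against $x$ gives the Pohozaev identity
\begin{equation}\label{poh}
\int_\Omega h^2=8\pi-I,\qquad I=k\int_{\partial\Omega}|\partial_ru|^2=I_\rho+I_\varphi,
\end{equation}
where $I_\rho$ and $I_\varphi$ are the contributions of $\partial_r\rho$ and $\partial_r\varphi$. Suppose that the diameter of the zero set of $u$ tends to infinity along a subsequence. We pass to further subsequences freely.

\medskip\noindent\emph{Step 1: the vortices.} Since $I\le8\pi$, a limit of translates of $u$ in a half-plane has the Cauchy data of a constant of modulus one. It is therefore constant, by unique continuation. By \eqref{quant}, a limit in the whole plane is either a constant of modulus one or has nonzero degree. Hence there are points $a_j=o(k)$, with diverging mutual distances, around which $u$ converges to entire solutions of degrees $n_j\ne0$, and $h\to0$ as $\delta,k\to\infty$. Moreover $\sum n_j=2$ and $\sum n_j^2\le4$. There are at least two points, so $n_j=\pm1$. By \cite{Mir}, we can take the $a_j$ to be the zeroes of $u$, and (a) holds with $\xi_j=0$.

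Now set
$$\Theta=\sum_jn_j\big(\theta(x-a_j)+\arg(1-k^{-2}\bar a_jx)\big),$$
so that $u=e^{i\Theta}$ on $\partial\Omega$. We claim that (b) holds. Let $\n=\sup_{\delta\ge2}|\nabla\varphi|/Q$. We have $\|\jb{x-\cdot}^{-2}Q\|_{3/2}\le CQ(x)$. By \eqref{poh}, $h$ is small in $L^3\cap C^1$ on $\{\delta\ge R_1\}$ when $R_1$ and $k$ are large. So \eqref{psi}, \eqref{L1} and H\"older's inequality give $\n\le C(R_1)+\frac12\n$. Then (b) follows as in Proposition \ref{pinned}.

Let $d$ be the least distance between the $a_j$. Formula \eqref{res0} on $B_{d/4}(a_j)$ shows that the regular part of $2i\partial\Theta$ at $a_j$ is $O(d^{-2})$. After rescaling by $d$, the vortices at bounded distance from a closest pair thus converge to a forceless configuration. Such a configuration satisfies $(\sum n_j)^2=\sum n_j^2$. So it has four points, with degrees $\sigma_q$. Put the negative one at $0$. The monic cubic $p$ vanishing at the other three then satisfies $xp''=2p'$, so $p=x^3-c$. We conclude that
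$$a_q=a_0+\lambda(e_q+o(1)),\qquad|\lambda|\to\infty,\quad|\lambda|=o(k).$$
Proposition \ref{second} applies at each vortex. In the layer $k-r\le2\ln^2k$ we have $\K(u)=O(k^{-4})$. Therefore \eqref{far} and \eqref{four} give
\begin{equation}\label{lower}
\int_\Omega\K(u)\ge8\pi+|\lambda|^{-4}-Ck^{-5/2}.
\end{equation}

\medskip\noindent\emph{Step 2: an upper bound.} Let $\Phi=\frac1{2\pi x}*(h^2\mathbf 1_\Omega)$. Then $\int_{\R^2}|\partial\Phi|^2=\frac14\int_\Omega h^4$, and $\omega-\partial\Phi$ is holomorphic in $\Omega$. Outside $\Omega$, the function $\Phi$ is holomorphic and vanishes at infinity. Hence $\partial\Phi$ is orthogonal to holomorphic functions both in $L^2(\Omega)$ and in $L^2(\partial\Omega)$. It follows that
$$\int_\Omega\big(\tfrac14h^4-|\omega|^2\big)\le\int_{\R^2\setminus\Omega}|\partial\Phi|^2\le\frac k2\int_{\partial\Omega}|\omega|^2\le\frac{16\pi+CI}{k^2}.$$
In the last step we used $|\omega|\le4k^{-2}+|\partial_ru|^2\le Ck^{-2}$ on $\partial\Omega$. By \eqref{ident} and \eqref{poh},
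\begin{equation}\label{upper}
\int_\Omega\K(u)\le8\pi+\frac{16\pi}{k^2}-(1-Ck^{-2})(I_\rho+I_\varphi).
\end{equation}

In the boundary layer (b) gives $|\nabla\varphi|\ge2k^{-1}-Ck^{-2}\ln^2k$. So $(-\Delta+2)(1-\rho)\ge4k^{-2}(1-k^{-1/2})$ there, by \eqref{polar}. Compare $1-\rho\ge0$ with the radial solution of the corresponding equation which vanishes on both boundary circles of the layer. We get $|\partial_r\rho|\ge2\sqrt2\,k^{-2}(1-Ck^{-1/2})$ on $\partial\Omega$, and so
\begin{equation}\label{Irho}
I_\rho\ge16\pi k^{-2}-Ck^{-5/2}.
\end{equation}

On $\partial\Omega$ we have $k\,\partial_r\Theta=2\,\hbox{Im}\sum_{l\ge1}p_lx^{-l}$, where $p_l=\sum_q\sigma_qa_q^l$. By \eqref{psi},
$$\int_{\partial\Omega}x^l\,\partial_r\psi=-\int_\Omega h\nabla\varphi\cdot\nabla x^l,$$
which is $O(1)$ for $l=1$ and $O(|\lambda|^2+k)$ for $l=3$. If $|a_0|\ge|\lambda|/10$, then $|p_1|\ge|\lambda|/6$. Otherwise $|p_3|\ge2|\lambda|^3$. In either case Bessel's inequality gives
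\begin{equation}\label{Iphi}
I_\varphi\ge c\,(|\lambda|/k)^6-Ck^{-4}.
\end{equation}

Combining \eqref{lower}--\eqref{Iphi}, we obtain
$$|\lambda|^{-4}+(|\lambda|/k)^6\le Ck^{-5/2}.$$
The left-hand side is at least $k^{-12/5}$, so this is impossible for large $k$. Theorem \ref{disc} is proved.\qed

\end{document}
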